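\documentclass{article}

\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ric}{\mathop{\mathrm{Ric}}\nolimits}
\newcommand{\tr}{\mathop{\mathrm{tr}}\nolimits}

\title{A generic metric is determined by its Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $M$ be a connected manifold of dimension at least 3. We prove that, if $M$ is closed, a generic Riemannian metric on $M$ is determined by its Ricci tensor up to a constant factor. We also settle the local existence problem for the equation $\Ric(g)=T$ with generic smooth $T$: a solution exists near a point if and only if $T$ is nondegenerate at that point. The obstruction is of Lewy type, and it can occur even when a formal solution exists. It also implies that a generic metric on any $M$, with or without boundary, is determined up to a constant factor by its Ricci tensor on every connected open set containing a point where this tensor degenerates. No boundary conditions are needed. The last section deals with multiples of a definite tensor.
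\end{abstract}

\section{Introduction}

This paper is devoted to the existence and the uniqueness of solutions to the prescribed Ricci curvature equation
\begin{align}\label{PRC}
\Ric(g)=T.
\end{align}
Here, $T$ is a symmetric $(0,2)$-tensor on a connected manifold $M$ of dimension $n\ge3$, and the unknown $g$ is a Riemannian metric. Let us first recall what is known about local existence. D.~DeTurck proved in~\cite{DDT81} that~\eqref{PRC} has a solution near every point where $T$ is nondegenerate; see also~\cite[Chapter~5]{AB87}. At a degenerate point, the Bianchi identity may prevent~\eqref{PRC} from having even a formal solution. On the other hand, the Ricci tensors of many metrics do degenerate, and they do so stably. D.~DeTurck and H.~Goldschmidt studied degenerate tensors of constant rank in~\cite{DDTHG99}. The rank of a generic tensor, however, is not constant near any of its degenerate points.

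The uniqueness question asks whether two metrics with the same Ricci tensor must differ by a constant factor. R.~Hamilton~\cite{RH84} showed that they must if one of them is the round metric on a sphere. D.~DeTurck and N.~Koiso~\cite{DDTNK84} proved that, on a closed manifold, the two metrics share their Levi-Civita connection if one of them is a positive Einstein metric of nonnegative sectional curvature. Other results compare metrics within a conformal class~\cite{XX92} or within a symmetry class~\cite{JCDDT94}. In particular, J.~Lauret and C.~Will~\cite{LW22} established that, on most compact homogeneous spaces, the Ricci map on invariant metrics is generically \emph{locally} injective up to scaling. The survey~\cite{BP19} has further references. Uniqueness cannot hold for all metrics, as Riemannian products and Calabi--Yau manifolds demonstrate. To our knowledge, it has remained unknown whether it is the rule or the exception.

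Our starting point is A.~Pulemotov's paper~\cite{AP13}. It answers both questions near a boundary point, for tensors and metrics that are diagonal and depend on one coordinate $r$. The component of $T$ along $dr\otimes dr$ is assumed not to vanish. The solutions then come in families, and each of them is singled out by its induced metric and second fundamental form. We impose no symmetry, and the situation where this component passes through zero is central to our arguments.

Let us describe the results. The word ``generic'' refers to Baire category in the $C^\infty$ topology. Theorem~\ref{thm_closed} states that \emph{a generic metric $G$ on a closed manifold is, up to a constant factor, the only metric with Ricci tensor $\Ric(G)$}. The competing metrics are arbitrary; they need not be close to $G$ or generic themselves. Theorem~\ref{thm_exist} states that, \emph{for generic $T$, equation~\eqref{PRC} is solvable near a point if and only if $T$ is nondegenerate at that point}. Thus, D.~DeTurck's sufficient condition is generically necessary. Theorem~\ref{thm_uniq} connects the two phenomena. It states that \emph{a generic metric $G$ is determined by $\Ric(G)$, up to a constant factor, on every connected open set containing a point where $\Ric(G)$ degenerates}. The open set may be arbitrarily small, and no boundary data are prescribed. The last two theorems hold on every $M$, compact or not, with or without boundary.

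The mechanism is as follows. A generic tensor degenerates along a hypersurface $\{r=0\}$, apart from a smaller singular set. Near this hypersurface,~\eqref{PRC} implies a scalar equation modelled on the operator $r\Delta+3\,\partial/\partial r$. A regular solution of such an equation cannot be assigned boundary values at $r=0$ from either side. Matching the two sides therefore imposes infinitely many conditions, which we record in Theorem~\ref{thm_nec}. A generic $T$ violates them. When $T=\Ric(G)$ and $G$ is generic, they force every solution to agree with a constant multiple of $G$ to first order on the hypersurface. The passage from such conditions to generic statements follows the pattern of H.~Lewy's unsolvable equation~\cite{HL57} and of the vector fields without nonconstant first integrals found by L.~Nirenberg~\cite{LN74} and by H.~Jacobowitz and F.~Treves~\cite{JT83}. Metrics with everywhere nondegenerate Ricci tensor require a different argument. It relies on the variational nature of~\eqref{PRC} and occupies Section~\ref{sec_closed}. As a by-product, Section~\ref{sec_mult} shows that almost no multiple of any given definite tensor on a closed manifold is a Ricci tensor.

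N.B.: All metrics and tensors are smooth unless we explicitly place them in a Sobolev space.

\section{Tensors near a degenerate point}\label{sec_prelim}

Let $M$ be a connected manifold of dimension $n\ge3$, possibly with boundary. We equip the space of symmetric $(0,2)$-tensors on $M$ and the space of Riemannian metrics on $M$ with the topology of $C^\infty$ convergence on compact sets. Both are Baire spaces. A property is \emph{generic} if it holds outside a countable union of nowhere dense sets. This section introduces notation and establishes the basic estimates.

In coordinates $z=(z^0,\ldots,z^{n-1})$, set $\Box=g^{kl}\partial_k\partial_l$ and $V^k=V^k(g)=g^{ij}\Gamma^k_{ij}$. We sum over repeated indices. The standard formula
\begin{align}\label{Ric}
\Ric(g)_{ij}=-\tfrac12\Box g_{ij}+\tfrac12\big(g_{ik}\partial_jV^k+g_{jk}\partial_iV^k\big)+Q_{ij}(g,\partial g)
\end{align}
holds with a smooth function $Q$. The Bianchi identity reads $\beta_g(\Ric(g))=0$, where
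\begin{align}\label{Bianchi}
\beta_g(T)_k=g^{ij}\big(\partial_iT_{jk}-\tfrac12\partial_kT_{ij}\big)-T_{kl}V^l.
\end{align}
By a \emph{ball}, we mean an open coordinate ball $D$ whose closure is compact and lies in a chart of the interior of $M$. Let $\mathcal C_N(D)$ be the set of metrics $g$ on $D$ with $\|g\|_{C^{n+3}}+\|g^{-1}\|_{C^0}\le N$.

If $\Ric(g)=T$ and $T$ is nondegenerate, the Bianchi identity expresses $V$ through $z$ and $g$. As in~\cite{DDT81}, formula~\eqref{Ric} turns into an elliptic system
\begin{align}\label{elliptic}
\Box g_{ij}=F_{ij}(z,g,\partial g).
\end{align}
This has two consequences. Firstly, Schauder estimates bound all the derivatives of a solution $g\in\mathcal C_N(D)$ on compact subsets of $D$. Secondly, the difference $h$ of two solutions locally satisfies $|\Box h|\le C(|h|+|\partial h|)$. By Aronszajn's theorem~\cite{NA57}, two solutions on a connected open set where $T$ is nondegenerate coincide if they agree near one point.

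Next, we need some linear algebra. Fix a scalar product on $\mathbb R^n$, denote its inverse by $I$, and write $|\eta|^2=I(\eta,\eta)$. Given a symmetric $(2,0)$-tensor $E$, a covector $\eta$, and a vector $Z$, set
\begin{align*}
\Lambda(E,\eta,Z)=E\eta\odot Z-\tfrac12\eta(Z)E,\qquad E_\eta=|\eta|^2E-E(\eta,\eta)I,
\end{align*}
where $Y\odot Z=\frac12(Y\otimes Z+Z\otimes Y)$. We turn polynomials in $\eta$ into differential operators by substituting $\partial$ for $\eta$. For instance,
\begin{align*}
\langle\Lambda(E,\partial,Z),\tau\rangle=E^{ij}\big(\partial_i\tau_{jk}-\tfrac12\partial_k\tau_{ij}\big)Z^k.
\end{align*}
Let $L=L(\partial)$ be the linearization of $\Ric$ at our scalar product, viewed as a flat metric. By~\eqref{Ric}, the transpose of $L(\eta)$ is
\begin{align}\label{Lstar}
L^*(\eta)W=-\tfrac12|\eta|^2W+\Lambda(I,\eta,W\eta).
\end{align}

\begin{lemma}\label{lem_alg}
The following statements hold.
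\begin{enumerate}
\item $\Lambda(E,\eta,Z)\eta=\frac12E(\eta,\eta)Z$ and $L^*(\eta)\Lambda(E,\eta,Z)=-\frac12\Lambda(E_\eta,\eta,Z)$.
\item If $E$ is nondegenerate and $\eta,Z$ are nonzero (possibly complex), then $\Lambda(E,\eta,Z)\ne0$.
\item If $E$ is not a multiple of $I$, then $E_\eta$ is nondegenerate for some real $\eta$. For this $\eta$ and every $Z\ne0$, we have $L^*(\eta)\Lambda(E,\eta,Z)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement follows by substitution. The second one holds because $E\eta\odot Z$ has rank 1 or 2, whereas $\eta(Z)E$ has rank 0 or $n\ge3$. For the third one, choose $\eta$ so that $E(\eta,\eta)/|\eta|^2$ is not an eigenvalue of $E$.
\end{proof}

Suppose $T$ is degenerate at an interior point $o$. We call $o$ a \emph{simple} degenerate point if the kernel of $T$ at $o$ is spanned by one vector $Z$ and $Z^iZ^jZ^k\partial_kT_{ij}\ne0$ at $o$. The following normal form is familiar from the study of signature change; cf.~\cite{KK94}. The indices $a,b$ run from 1 to $n-1$.

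\begin{lemma}\label{lem_normal}
Near a simple degenerate point $o$, there are coordinates $z=(r,q^1,\ldots,q^{n-1})$ centered at $o$ such that
\begin{align}\label{normal}
T=r\sigma(z)\,dr\otimes dr+T_{ab}(z)\,dq^a\otimes dq^b,\qquad \sigma\ne0,\quad\det(T_{ab})\ne0.
\end{align}
Every tensor close to $T$ takes this form in nearby coordinates, which depend continuously on the tensor.
\end{lemma}

\begin{proof}
Let $r$ be the determinant of $T$ in some chart. Simplicity implies $dr(Z)\ne0$. Hence $T$ is nondegenerate on $\ker dr$ near $o$. Choose the functions $q^a$ on a fixed hypersurface transverse to $Z$, and extend them to be constant along the line field $T$-orthogonal to $\ker dr$. Then $T_{0a}=0$. Because $\det T$ equals $r$ times a nonvanishing function, so does $T_{00}$.
\end{proof}

\begin{lemma}\label{lem_generic}
Let $T$ be either a generic tensor or the Ricci tensor of a generic metric. Then the non-simple degenerate points form a closed subset of the interior of $M$ that is a finite union of submanifolds of codimension at least~2. Every degenerate point in $M$ is a limit of simple ones.
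\end{lemma}

\begin{proof}
Symmetric matrices of corank $m$ form a submanifold of codimension $m(m+1)/2$. Thus, the non-simple degenerate 1-jets of tensors form a closed finite union of submanifolds of codimension at least 2. The same is true of the 3-jets of metrics $G$ for which $\Ric(G)$ has a non-simple degeneracy. Indeed, if $f$ and $df$ vanish at $o$, replacing $G$ by $e^{2f}G$ changes the Ricci tensor at $o$ by $-(n-2)\nabla^2f-(\Delta f)G$, which is an arbitrary symmetric tensor. So the map taking the jet to the Ricci tensor at $o$ is a submersion. If $Z$ is a unit vector and $f=\epsilon u^3$ with $u(o)=0$ and $du(o)=G(Z,\cdot)$, then the Ricci tensor at $o$ is unchanged, while $Z^iZ^jZ^k\partial_k\Ric_{ij}$ changes by $-6(n-1)\epsilon$.

By Thom's transversality theorem, the jet of a generic tensor or metric is transverse to all these submanifolds and to the corank 1 submanifold, both in the interior and along $\partial M$. This proves the first assertion. At a point of corank $m\ge1$, transversality means that the Schur complement of a nondegenerate block of $T$ of size $n-m$ is a submersion into the symmetric $m\times m$ matrices. Hence $\det T$ takes both signs at interior points arbitrarily close by. A short path that joins two such points and avoids the non-simple ones must contain a simple degenerate point.
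\end{proof}

Assume now that $T$ has the form~\eqref{normal} on the closure of a ball $D$. We allow a perturbation $\tau$ and consider a metric $g$ on $D$ with $\Ric(g)=T+\tau$. Denote
\begin{align*}
\theta=\beta_g(\tau),\qquad v=V^0,\qquad X=g^{0k}\partial_k,\qquad S_{ijk}=\tfrac12(\partial_iT_{jk}+\partial_jT_{ik}-\partial_kT_{ij}).
\end{align*}
The letter $F$ will stand for various smooth functions of $(z,g,\partial g,\theta,\partial\theta,\tau)$ determined by $T$.

\begin{lemma}\label{lem_eq}
The equalities
\begin{align}
rv&=\sigma^{-1}\big(g^{ij}S_{ij0}+\theta_0\big),\label{eq_rv}\\
\Box g_{ij}&=g_{i0}\partial_jv+g_{j0}\partial_iv+F,\label{eq_g}\\
r\Box v+3Xv&=\sigma^{-1}\Box\theta_0+F\label{eq_v}
\end{align}
hold on $D$.
\end{lemma}

\begin{proof}
The Bianchi identity gives $T_{kl}V^l=g^{ij}S_{ijk}+\theta_k$. For $k=0$, this is~\eqref{eq_rv}. For $k\ge1$, it shows that $\partial_jV^a$ is of type $F$, so~\eqref{eq_g} follows from~\eqref{Ric}. Note that $v$ is of type $F$ by its definition, and so is $r\partial_jv$ by~\eqref{eq_rv}. Applying $\Box$ to~\eqref{eq_rv} and using~\eqref{eq_g}, we find
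\begin{align*}
r\Box v+2Xv&=\sigma^{-1}S_{ij0}\Box g^{ij}+\sigma^{-1}\Box\theta_0+F\\
&=-2\sigma^{-1}S_{0j0}g^{jk}\partial_kv+\sigma^{-1}\Box\theta_0+F.
\end{align*}
Since $2S_{0j0}=\partial_j(r\sigma)$, the first term in the last line is $-Xv+F$.
\end{proof}

\begin{lemma}\label{lem_est}
Let $s\ge n+2$ be an integer. Suppose $g\in\mathcal C_N(D)$ and $\|\tau\|_{H^{s+2}}+\|\theta\|_{H^{s+2}}\le N$. Then $g$ and $rv$ are bounded in $H^{s+2}_{\rm loc}(D)$, the function $v$ is bounded in $H^{s+1}_{\rm loc}(D)$, and
\begin{align}\label{remainder}
(r\Box+3X)\partial_1^sv-\sigma^{-1}\Box\partial_1^s\theta_0
\end{align}
is bounded in $H^1_{\rm loc}(D)$. On a given compact set, the bounds depend only on $N$, $s$, and bounds for $\sigma^{\pm1}$, $(T_{ab})^{\pm1}$, and their derivatives.
\end{lemma}

\begin{proof}
If $u$ has compact support in $D$ and $\kappa\ge1$ is a constant, integration by parts yields
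\begin{align*}
\int(r\Box u+\kappa Xu)Xu=(\kappa-1)\int(Xu)^2+\frac12\int g^{00}|du|_g^2+O\Big(\int|r||\partial u|^2\Big).
\end{align*}
Therefore,
\begin{align}\label{energy}
\|\partial u\|_{L^2}\le C\big(\|r\Box u+\kappa Xu\|_{L^2}+\|r\partial u\|_{L^2}\big).
\end{align}

All Sobolev spaces in the rest of the proof are local. Assume that $g$ and $rv$ are bounded in $H^{j+1}$ and $v$ is bounded in $H^j$, where $n+2\le j\le s$. For $j=n+2$, this follows from the hypotheses and~\eqref{eq_rv}. We will raise $j$ by 1.

The right-hand side of~\eqref{eq_v} is bounded in $H^j$. The functions $r\partial_k\partial_lv$ and $\partial_kv$ are bounded in $H^{j-1}$. For a multi-index $\alpha$ of length $j$, the commutator of $\partial^\alpha$ with multiplication by $g^{kl}$ is bounded from $H^{j-1}$ to $L^2$ because $j>n/2+1$. Applying $\partial^\alpha$ to~\eqref{eq_v}, we see that
\begin{align*}
r\Box\partial^\alpha v+3X\partial^\alpha v+\alpha_0\Box\partial^{\alpha-e_0}v
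=\big(r\Box+(3+\alpha_0)X\big)\partial^\alpha v+\alpha_0g^{al}\partial_l\partial^{\alpha-e_0+e_a}v
\end{align*}
is bounded in $L^2$. Here, $e_i$ are the unit multi-indices. We bound the gradient of $\partial^\alpha v$ in $L^2$ by induction on $\alpha_0$. The last term above either is absent or is bounded by the induction hypothesis. We may thus apply~\eqref{energy} to $\chi\partial^\alpha v$ with a cutoff function $\chi$. All the extra terms are controlled by $\partial^\alpha v$ and $r\partial\partial^\alpha v$, which are bounded in $L^2$.

It follows that $v$ is bounded in $H^{j+1}$. Elliptic estimates for~\eqref{eq_g} then bound $g$ in $H^{j+2}$, and~\eqref{eq_rv} does the same for $rv$. This completes the induction on $j$. Finally, apply $\partial_1^s$, which commutes with multiplication by $r$, to~\eqref{eq_v}. The term $F$ is now bounded in $H^{s+1}$. The commutators of $\partial_1^s$ with the coefficients map $H^s$ to $H^1$, and they act on $r\partial_k\partial_lv$, $\partial_kv$, and $\partial_k\partial_l\theta_0$, all of which are bounded in $H^s$. This gives the bound for~\eqref{remainder}.
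\end{proof}

Given a ball $D$, let $\mathcal O(D)$ be the set of tensors on $M$ that degenerate somewhere in $D$ and have only simple degenerate points in $\overline D$. This set is open.

\begin{lemma}\label{lem_compact}
Suppose $T_j\to T$ in $\mathcal O(D)$ and $\Ric(g_j)=T_j$ on $D$ with $g_j\in\mathcal C_N(D)$. Then a subsequence of $g_j$ converges in $C^\infty_{\rm loc}(D)$ to some $g\in\mathcal C_N(D)$ with $\Ric(g)=T$.
\end{lemma}

\begin{proof}
All the derivatives of $g_j$ are locally bounded. Near a nondegenerate point of $T$, this follows from~\eqref{elliptic}. Near a degenerate one, use the coordinates for $T_j$ from Lemma~\ref{lem_normal}, and apply Lemma~\ref{lem_est} with $\tau=0$.
\end{proof}

\section{Prescribed Ricci curvature near a degenerate point}\label{sec_local}

In this section, we answer two questions for generic data:
\begin{enumerate}
\item Can~\eqref{PRC} be solved near a point where $T$ degenerates?
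\item If $T=\Ric(G)$, are there solutions near such a point other than the constant multiples of $G$?
\end{enumerate}
Both answers come from a necessary condition on small, highly concentrated perturbations of $T$.

Suppose $T$ has the form~\eqref{normal} on the closure of a ball $D$ centered at 0. Denote $Z=\partial/\partial r$. Fix an integer $s\ge n+2$, and set $\mu=s+2-n/2$. The parameter $\rho$ will run through a sequence of positive numbers tending to 0. We write $f_\rho=O_*(\rho^m)$ if the components of $\rho^{-m}f_\rho(\rho z)$ are bounded in $C^\infty_{\rm loc}(\{r>0\})$, and $f_\rho\sim\rho^m\hat f$ if they converge there to the components of $\hat f$. Consider metrics $g_\rho$ and tensors $\tau_\rho$ such that
\begin{align}\label{family}
g_\rho\in\mathcal C_N(D),\qquad\Ric(g_\rho)=T+\tau_\rho,\qquad\tau_\rho=O_*(\rho^\mu),\qquad g_\rho(0)\to\gamma.
\end{align}
We always assume that $\tau_\rho(\rho z)$ is supported in a fixed compact subset of $\{r>0\}$.

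\begin{lemma}\label{lem_Taylor}
The difference between $g_\rho^{-1}$ and its first-order Taylor polynomial at $0$ is $O_*(\rho^{3/2})$. Consequently, $V(g_\rho)=V(g_\rho)(0)+O_*(\rho^{1/2})$. If $\tau_\rho\sim\rho^{\mu+1}\hat\tau$, then $\beta_{g_\rho}(\tau_\rho)\sim\rho^\mu\hat\theta$, where $\hat\theta(Z)=\langle\Lambda(\gamma^{-1},\partial,Z),\hat\tau\rangle$.
\end{lemma}

\begin{proof}
Write $T_\rho=T+\tau_\rho$. The metric $\tilde g(z)=g_\rho(\rho z)$ has Ricci tensor $\rho^2T_\rho(\rho z)$. By~\eqref{normal} and the inequality $\mu\ge2$, we have $\rho T_\rho^{-1}=O_*(1)$ and $\partial T_\rho=O_*(1)$. The Bianchi identity thus expresses $V(\tilde g)$ as a linear function of $\tilde g^{-1}$ whose coefficients are bounded in $C^\infty_{\rm loc}(\{r>0\})$. Schauder estimates for~\eqref{elliptic} show that $\tilde g$ is bounded in this space. The difference in question is therefore $O_*(1)$. After rescaling, it is also $O(\rho^2)$ in $C^0_{\rm loc}$ by Taylor's theorem. Interpolation between $C^0$ and $C^j$ with large $j$ proves the first assertion. The other two follow from it and from~\eqref{Bianchi}.
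\end{proof}

Let $x=r/\sqrt{\gamma^{00}}$ be the signed $\gamma$-distance to the hyperplane $\{r=0\}$, and let $y$ be the $\gamma$-orthogonal projection onto it. For a nonzero covector $\xi$ on this hyperplane, define
\begin{align*}
\Phi_\xi=K_0(|\xi|x)e^{i\xi(y)},\qquad x>0.
\end{align*}
The norm of $\xi$ is taken with respect to $\gamma$. The symbols $K_\nu$ and $I_\nu$ denote the modified Bessel functions.

\begin{theorem}\label{thm_nec}
Assume that~\eqref{family} holds and $\beta_{g_\rho}(\tau_\rho)\sim\rho^\mu\hat\theta$. Then
\begin{align}\label{nec}
\int\hat\theta(Z)\,\Phi_\xi\,dz=0
\end{align}
for every $\xi\ne0$.
\end{theorem}

\begin{proof}
Our choice of $\mu$ makes $\tau_\rho$ and $\beta_{g_\rho}(\tau_\rho)$ bounded in $H^{s+2}$. Hence Lemma~\ref{lem_est} applies uniformly in $\rho$. Set $v_\rho=V^0(g_\rho)$ and
\begin{align*}
u_\rho(z)=\rho^{n/2-1}(\partial_1^sv_\rho)(\rho z).
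\end{align*}
The gradients of $u_\rho$ are uniformly bounded in $L^2$ on balls that exhaust $\mathbb R^n$. A subsequence of them converges weakly on compact sets to the gradient of a function $u$, and $\partial u\in L^2(\mathbb R^n)$. Expression~\eqref{remainder} is bounded in $H^1$, and hence in $L^{2n/(n-2)}$, near 0. Its $L^2$ norm on $\{|z|<c\rho\}$ therefore tends to 0 for every $c$. Multiply this expression by $\rho^{n/2}$, evaluate it at $\rho z$, and let $\rho\to0$. Since $g_\rho(\rho z)\to\gamma$ in $C^1_{\rm loc}(\mathbb R^n)$, we obtain
\begin{align*}
x\Delta u+3\partial_xu=\Delta\psi
\end{align*}
on $\mathbb R^n$ in the sense of distributions. Here, $\Delta$ is the Laplacian of $\gamma$, and $\psi$ is a nonzero constant multiple of $\partial_1^s\hat\theta(Z)$. Note that $\psi\in C_c^\infty(\{x>0\})$.

Let $U$ and $\Psi$ be the Fourier transforms of $u$ and $\psi$ in $y$, taken with the kernel $e^{i\xi(y)}$. For almost every $\xi$, the function $U=U(\cdot,\xi)$ lies in $H^1(\mathbb R)$ and satisfies
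\begin{align}\label{ODE}
x(U''-|\xi|^2U)+3U'=\Psi''-|\xi|^2\Psi.
\end{align}
On each half-line, the homogeneous equation has the solutions $I_1(|\xi||x|)/|x|$ and $K_1(|\xi||x|)/|x|$. The former has a nonzero limit at 0 and grows exponentially. The latter is unbounded at 0 and decays exponentially. It follows that $U=0$ on $(-\infty,0]$. By continuity, $U$ vanishes for small positive $x$ as well. Moreover, it decays exponentially as $x\to\infty$.

The function $\omega=xK_1(|\xi|x)$ satisfies
\begin{align*}
\omega''-|\xi|^2\omega=\omega'/x=-|\xi|K_0(|\xi|x).
\end{align*}
In particular, $(x\omega)''-|\xi|^2x\omega-3\omega'=0$. Multiplying~\eqref{ODE} by $\omega$ and integrating by parts over $(0,\infty)$, we find $\int\psi\,\Phi_\xi\,dz=0$. The vector $\partial_1$ is tangent to $\{r=0\}$, so this integral is the integral in~\eqref{nec} times a nonzero polynomial in $\xi$. Thus,~\eqref{nec} holds for almost all $\xi$ and, by continuity, for all $\xi\ne0$.
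\end{proof}

Two elementary lemmas will help us exploit~\eqref{nec}. By a \emph{profile}, we mean a symmetric $(0,2)$-tensor with compact support in $\{r>0\}$.

\begin{lemma}\label{lem_Phi}
Let $P$ and $Q$ be polynomials. If $P(\partial)\Phi_\xi=0$ for all $\xi\ne0$, then $P=0$. If $P(\partial)(x\Phi_\xi)+Q(\partial)\Phi_\xi=0$, then $P(-|\xi|,i\xi)=0$ in the coordinates $(x,y)$.
\end{lemma}

\begin{proof}
Being unbounded at 0, the function $K_0$ solves no nontrivial homogeneous linear equation with constant coefficients. This proves the first assertion. For the second one, divide by $x\Phi_\xi$, let $x\to\infty$, and use the fact that $K_0^{(j)}/K_0\to(-1)^j$ at infinity.
\end{proof}

\begin{lemma}\label{lem_select}
Suppose $J(p,\hat h,\xi)\in\mathbb C$ is linear in the profile $\hat h$ and continuous in $(p,\xi)$, where $\xi\ne0$ and $p$ ranges over a compact set. Assume that translating $\hat h$ by a vector $q\in\{r=0\}$ multiplies $J$ by $e^{i\xi(q)}$. If $J(p,\cdot,\cdot)\not\equiv0$ for every $p$, then there is a single profile $\hat h$ such that $J(p,\hat h,\cdot)\not\equiv0$ for every $p$.
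\end{lemma}

\begin{proof}
By compactness, there are profiles $\hat h_1,\ldots,\hat h_m$, a compact annulus $\Xi$, and $\delta>0$ such that $\sum_l\int_\Xi|J(p,\hat h_l,\xi)|^2d\xi\ge\delta$ for all $p$. Let $\hat h$ be the sum of the translates of $\hat h_l$ by vectors $q_l$. By the Riemann--Lebesgue lemma, the cross terms in $\int_\Xi|J(p,\hat h,\xi)|^2d\xi$ tend to 0 as the distances between the $q_l$ tend to infinity. The convergence is uniform in $p$ because the products $J(p,\hat h_l,\cdot)\overline{J(p,\hat h_{l'},\cdot)}$ range over a compact subset of $L^1(\Xi)$.
\end{proof}

We can now answer the first question.

\begin{theorem}\label{thm_exist}
A generic symmetric $(0,2)$-tensor $T$ on $M$ has the following property. For every $o\in M$, equation~\eqref{PRC} has a solution on some neighborhood of $o$ if and only if $T$ is nondegenerate at $o$.
\end{theorem}

\begin{proof}
The ``if'' part is D.~DeTurck's theorem~\cite{DDT81}; when $o\in\partial M$, one first extends $T$ across the boundary. To prove the converse, fix a countable base of the interior of $M$ consisting of balls. For $D$ in this base and $N\in\mathbb N$, set
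\begin{align*}
\mathcal Y(D,N)=\{T\in\mathcal O(D)\,|\,T=\Ric(g)\mbox{ on }D\mbox{ for some }g\in\mathcal C_N(D)\}.
\end{align*}
By Lemma~\ref{lem_generic}, it suffices to show that these sets are nowhere dense. Lemma~\ref{lem_compact} tells us that $\mathcal Y(D,N)$ is closed in $\mathcal O(D)$. Assume it has an interior point $T$.

Pass to the coordinates~\eqref{normal} on a smaller ball around a degenerate point of $T$ in $D$. The values $\gamma$ of the metrics from $\mathcal C_N(D)$ at the origin lie in a compact set of scalar products. Define
\begin{align*}
J(\gamma,\hat\tau,\xi)=\int\langle\Lambda(\gamma^{-1},\partial,Z),\hat\tau\rangle\,\Phi_\xi\,dz.
\end{align*}
If $J(\gamma,\cdot,\cdot)$ vanished identically, we would have $\Lambda(\gamma^{-1},\partial,Z)\Phi_\xi=0$ for all $\xi$. Lemmas~\ref{lem_Phi} and~\ref{lem_alg} rule this out. Let $\hat\tau$ be the profile provided by Lemma~\ref{lem_select}, and set $\tau_\rho(z)=\rho^{\mu+1}\hat\tau(z/\rho)$.

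A basic neighborhood of $T$ restricts only finitely many derivatives. Hence, if $s$ is large enough, $T+\tau_\rho\in\mathcal Y(D,N)$ for all small $\rho$. A subsequence of the corresponding metrics $g_\rho$ satisfies~\eqref{family} on the smaller ball, possibly with a larger $N$. Lemma~\ref{lem_Taylor} and Theorem~\ref{thm_nec} give $J(\gamma,\hat\tau,\cdot)\equiv0$. This contradicts the choice of $\hat\tau$.
\end{proof}

\begin{remark}
The obstruction is not a formal one. Suppose $\Ric(G)$ has a simple degenerate point $o$ and takes the form~\eqref{normal} near it. The perturbations in the proof are supported on one side of $\{r=0\}$. We may therefore run the same argument, with balls $D$ centered at $o$, in the closed affine space of tensors equal to $\Ric(G)$ on $\{r\le0\}$. For a generic $T$ in this space,~\eqref{PRC} has no solution near $o$. Yet $G$ solves~\eqref{PRC} on $\{r\le0\}$ and, in particular, to infinite order at $o$.
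\end{remark}

To answer the second question, we need unique continuation from the degenerate set. The argument below is a version of unique continuation at infinity on asymptotically hyperbolic manifolds, which is due to R.~Mazzeo~\cite{RM91}.

\begin{lemma}\label{lem_UC}
Suppose $\Ric(g)=\Ric(G)=T$ near $0$, where $T$ has the form~\eqref{normal}. If $g-G$ and its first derivatives vanish on $\{r=0\}$, then $g=G$ near $0$.
\end{lemma}

\begin{proof}
Set $h=g-G$ and $u=V^0(g)-V^0(G)$. Let $\Box$ and $X$ refer to $G$. Lemma~\ref{lem_eq} with $\tau=0$ implies
\begin{align}\label{diff}
|r\Box u+3Xu|\le C(|h|+|\partial h|),\qquad|\Box h|\le C(|h|+|\partial h|+|\partial u|).
\end{align}
Assume $h=O(r^{j+1})$ and $u=u_j(q)r^j+O(r^{j+1})$, as is the case for $j=1$. The coefficient of $r^{j-1}$ in $r\Box u+3Xu$ is $j(j+2)G^{00}u_j$. The first inequality forces $u_j=0$. The second one then gives $\Box h=O(r^j)$, whence $h=O(r^{j+2})$. Thus, $h$ vanishes to infinite order on $\{r=0\}$. Estimating $\partial u$ by means of~\eqref{eq_rv}, we also obtain from~\eqref{diff} that
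\begin{align}\label{ineq}
r^2|\Box h|\le C(|h|+|r||\partial h|).
\end{align}

We work in $\{r>0\}$, the other side being analogous. Fix a small $\delta>0$. Denote $t=r/(\delta^2-|q|^2)$ and $\Omega=\{|q|<\delta,\ 0<t<\epsilon\}$. We claim that, for small $\epsilon$ and all large $\lambda$,
\begin{align}\label{Carleman}
\int t^{-2\lambda}\big(\lambda^3|w|^2+\lambda r^2|\partial w|^2\big)\le C\int t^{-2\lambda}r^4|\Box w|^2,\qquad w\in C_c^\infty(\Omega).
\end{align}
Given $(r_0,q_0)\in\Omega$, write $z=(r_0,q_0)+r_0z'$ with $|z'|<1/2$. In the variables $z'=(r',q')$, the coefficients of $r_0^2\Box$ are $O(\epsilon)$-close to constants in every $C^j$. Up to an additive constant, the function $-\log t$ is $O(\epsilon)$-close to $\phi=-\log(1+r')$. The classical Carleman estimate~\cite[Theorem~8.3.1]{LH63} for a second-order elliptic operator $P$ with principal symbol $p$ states that
\begin{align*}
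\lambda^3\|e^{\lambda\phi}w\|_{L^2}^2+\lambda\|e^{\lambda\phi}\partial w\|_{L^2}^2\le C\|e^{\lambda\phi}Pw\|_{L^2}^2
\end{align*}
for compactly supported $w$ and large $\lambda$. Its hypothesis is that $d\phi\ne0$ and the Poisson bracket of the real and the imaginary parts of $p(z',\zeta+i\,d\phi)$ is positive wherever both vanish. The constants are uniform under small perturbations of $P$ and $\phi$. For our $\phi$ and constant coefficients $G^{kl}$, the bracket equals $4|G^{0k}(\zeta_k+i\partial_k\phi)|^2/(1+r')^2$. This is positive because $G^{00}\partial_0\phi\ne0$. Hence~\eqref{Carleman} holds, with uniform constants, for functions supported in any one of the balls $\{|z'|<1/2\}$. Cover $\Omega$ by such balls with bounded overlap, and use a partition of unity whose $j$th derivatives are $O(r^{-j})$. The commutator terms are absorbed when $\lambda$ is large. This proves the claim.

Choose a function $\chi(t)$ equal to 1 for $t\le\epsilon/3$ and to 0 for $t\ge2\epsilon/3$. Since $h$ vanishes to infinite order at $r=0$ and $t^{-1}\le\delta^2/r$, a cutoff in $r$ shows that~\eqref{Carleman} applies to the components of $\chi(t)h$. The functions $r\,\partial t$ and $r^2\partial^2t$ are bounded on $\Omega$. Using~\eqref{ineq} and absorbing, we obtain
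\begin{align*}
\lambda^3\int_{\Omega\cap\{t<\epsilon/3\}}t^{-2\lambda}|h|^2\le C(\epsilon/3)^{-2\lambda}.
\end{align*}
Letting $\lambda\to\infty$ shows that $h=0$ on $\Omega\cap\{t<\epsilon/3\}$.
\end{proof}

\begin{theorem}\label{thm_uniq}
A generic Riemannian metric $G$ on $M$ has the following property. Suppose $U\subset M$ is a connected open set containing a point where $\Ric(G)$ is degenerate. If a Riemannian metric $g$ on $U$ satisfies $\Ric(g)=\Ric(G)$, then $g=cG$ for a constant $c>0$.
\end{theorem}

\begin{proof}
Let $D$ and $N$ run through the same countable sets as in the proof of Theorem~\ref{thm_exist}. For $m=1,2$, let $\mathcal X_m(D,N)$ consist of the metrics $G$ such that $\Ric(G)\in\mathcal O(D)$ and some $g\in\mathcal C_N(D)$ with $\Ric(g)=\Ric(G)$ satisfies the $m$th of the following conditions:
\begin{enumerate}
\item The $G$-traceless part of $g$ has $G$-norm at least $1/N$ throughout $D$.
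\item The metric $g$ is proportional to $G$ at each degenerate point in $D$, and $|\nabla^Gg|_G\ge1/N$ throughout $D$.
\end{enumerate}
Simple degenerate points persist under perturbation. Together with Lemma~\ref{lem_compact}, this shows that both sets are closed in the open set $\Ric^{-1}(\mathcal O(D))$. We will prove that they have no interior points and are, consequently, nowhere dense.

Assume $G$ is an interior point of one of them. Introduce the coordinates~\eqref{normal} for $T=\Ric(G)$ around a degenerate point in $D$. The symbols $I$ and $L$ will refer to the scalar product $G(0)$. Given a profile $\hat h$ and $\nu\in\{\mu,\mu+1\}$, set
\begin{align*}
h_\rho(z)=\rho^{\nu+2}\hat h(z/\rho),\qquad\tau_\rho=\Ric(G+h_\rho)-\Ric(G)\sim\rho^\nu L\hat h.
\end{align*}
If $s$ is large enough, $G+h_\rho$ lies in $\mathcal X_m(D,N)$ for all small $\rho$. Let $g_\rho$ be the corresponding metrics. Passing to a subsequence, we may assume~\eqref{family}. Note that $G+h_\rho=G$ near $\{r=0\}$.

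Consider the case $m=1$, and take $\nu=\mu+1$. The limit $\gamma$ lies in a compact set, independent of $\hat h$, that contains no multiples of $G(0)$. By Lemma~\ref{lem_Taylor} and Theorem~\ref{thm_nec}, the quantity
\begin{align*}
J(\gamma,\hat h,\xi)&=\int\langle\Lambda(\gamma^{-1},\partial,Z),L\hat h\rangle\,\Phi_\xi\,dz\\
&=-\int\langle L^*(\partial)\Lambda(\gamma^{-1},\partial,Z)\Phi_\xi,\hat h\rangle\,dz
\end{align*}
vanishes for all $\xi$. However, Lemmas~\ref{lem_alg} and~\ref{lem_Phi} show that $J(\gamma,\cdot,\cdot)\not\equiv0$ for every $\gamma$ in the compact set. Starting from the profile given by Lemma~\ref{lem_select}, we reach a contradiction.

Consider the case $m=2$, and take $\nu=\mu$. Multiplying $g_\rho$ by constants bounded away from 0 and $\infty$, we arrange that $g_\rho(0)=G(0)=\gamma$. Let $E_\rho(z)$ be the linear part of $g_\rho^{-1}-G^{-1}$ at 0. Along a subsequence, $E_\rho\to E$. Since $g_\rho$ is proportional to $G$ on $\{r=0\}$, we have
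\begin{align*}
E(z)=\ell(z)I+xB,\qquad\tr B=0,
\end{align*}
with a linear function $\ell$ and a constant tensor $B$. The pair $p=(\ell,B)$ lies in a compact set, independent of $\hat h$, that does not contain $(0,0)$. The vectors $V(g_\rho)(0)-V(G)(0)$ converge to a vector $Y$ given in $\gamma$-orthonormal coordinates by
\begin{align}\label{Y}
Y^l=-\partial_iE^{il}+\tfrac12\partial_l\tr E.
\end{align}
The Bianchi identities for $G$ and $G+h_\rho$ imply
\begin{align*}
\beta_G(\tau_\rho)=(\beta_G-\beta_{G+h_\rho})(T+\tau_\rho)=O_*(\rho^{\mu+1}).
\end{align*}
Computing $(\beta_{g_\rho}-\beta_G)(\tau_\rho)$ from~\eqref{Bianchi} and Lemma~\ref{lem_Taylor}, we conclude that $\beta_{g_\rho}(\tau_\rho)\sim\rho^\mu\hat\theta$, where
\begin{align*}
\hat\theta(Z)=x\langle\Lambda(B,\partial,Z),L\hat h\rangle-(L\hat h)(Y,Z).
\end{align*}
The term $\ell(z)\langle\Lambda(I,\partial,Z),L\hat h\rangle$ is absent because $L^*(\eta)\Lambda(I,\eta,Z)=0$.

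Let $J(p,\hat h,\xi)=\int\hat\theta(Z)\Phi_\xi\,dz$. This function has the translation property required by Lemma~\ref{lem_select}. As before, that lemma and Theorem~\ref{thm_nec} will produce a contradiction once we show that $J(p,\cdot,\cdot)\equiv0$ implies $p=(0,0)$. If $J(p,\cdot,\cdot)\equiv0$, then
\begin{align}\label{second}
L^*(\partial)\Lambda(B,\partial,Z)(x\Phi_\xi)+L^*(\partial)(Y\odot Z)\Phi_\xi=0,\qquad\xi\ne0.
\end{align}
The complex covector $\eta=(-|\xi|,i\xi)$ satisfies $I(\eta,\eta)=0$. Lemmas~\ref{lem_Phi} and~\ref{lem_alg} give $B(\eta,\eta)\Lambda(I,\eta,Z)=0$, and so
\begin{align*}
0=B(\eta,\eta)=|\xi|^2B(dx,dx)-B(\xi,\xi)-2i|\xi|B(dx,\xi)
\end{align*}
for all $\xi$. Hence $B$ is a multiple of $I$. Being traceless, it vanishes. Now~\eqref{second} and Lemma~\ref{lem_Phi} show that $W=Y\odot Z$ satisfies $L^*(\eta)W=0$ for all real $\eta$. By~\eqref{Lstar}, we have $W(\eta,\eta)+W(\eta',\eta')=0$ for every orthonormal pair $\eta,\eta'$. Since $n\ge3$, this forces $W=0$, that is, $Y=0$. Finally,~\eqref{Y} becomes $Y=\frac{n-2}2\nabla\ell$, so $\ell=0$.

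Thus, a generic $G$ lies in none of the sets $\mathcal X_m(D,N)$ and satisfies the conclusions of Lemma~\ref{lem_generic}. Take such a $G$, and let $U$ and $g$ be as in the theorem. The metric $g$ is proportional to $G$ at every simple degenerate point in $U$. Otherwise, $G$ would lie in $\mathcal X_1(D,N)$ for a small ball $D$ containing this point and a large $N$. Similarly, using $\mathcal X_2(D,N)$, we find that $\nabla^Gg=0$ at all such points. There is at least one of them in $U$. Near it, the proportionality factor is a constant $c$ along the degenerate hypersurface, and Lemma~\ref{lem_UC} yields $g=cG$.

Remove the boundary points and the non-simple degenerate points from $U$. The resulting set $U'$ is connected and dense in $U$. The set of points of $U'$ near which $g=cG$ is open and nonempty. It is also closed in $U'$. At a nondegenerate limit point, this follows from unique continuation for~\eqref{elliptic}. At a simple degenerate one, the same principle gives $g=cG$ on one side of the hypersurface, and Lemma~\ref{lem_UC} gives it on the other side. Hence $g=cG$ on $U$.
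\end{proof}

\begin{remark}
Theorem~\ref{thm_uniq} contrasts with the situation near a nondegenerate point. There,~\eqref{PRC} reduces to an elliptic system, and local solutions are plentiful; see~\cite{DDT81} and the explicit families in~\cite{AP13}.
\end{remark}

\section{The case of a closed manifold}\label{sec_closed}

From now on, $M$ is closed. Our goal is the following result.

\begin{theorem}\label{thm_closed}
A generic Riemannian metric $G$ on a closed connected manifold of dimension $n\ge3$ has the following property: every Riemannian metric $g$ with $\Ric(g)=\Ric(G)$ equals $cG$ for a constant $c>0$.
\end{theorem}

In view of Theorem~\ref{thm_uniq}, it remains to deal with the open set $\mathcal N$ of metrics whose Ricci tensor is nondegenerate everywhere. This set is never empty, since $M$ carries a metric of negative Ricci curvature~\cite{JL94}.

Following a custom from general relativity, we replace $g$ by the tensor density $A(g)=g^{-1}dV_g$. Since $n\ge3$, this is a pointwise diffeomorphism onto the positive-definite symmetric $(2,0)$-tensor densities, and $A(cg)=c^{n/2-1}A(g)$. Write $R(A)$ for the Ricci tensor of the metric corresponding to $A$. Let $H_A$, $R_A''$, and $R_A'''$ be the first three derivatives of $R$ at $A$. The trace of the linearized Ricci tensor is a divergence. Therefore, the total scalar curvature $\mathcal S(A)=\int\langle A,R(A)\rangle$ satisfies
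\begin{align}\label{gradient}
d\mathcal S_A(w)=\int\langle w,R(A)\rangle;
\end{align}
cf.~\cite[Theorem~3.1]{RH84}. It follows that $H_A$ is symmetric and $\int\langle w_1,R_A''(w_2,w_3)\rangle$ is totally symmetric. Scale invariance gives $H_AA=0$.

For $A=A(g)$, the density $\beta_g(T)\,dV_g$ is given by the bilinear expression
\begin{align*}
\mathcal B(A,T)_k=\partial_i(A^{ij}T_{jk})-\tfrac12A^{ij}\partial_kT_{ij}.
\end{align*}
Differentiating the identity $\mathcal B(A,R(A))=0$, we see that
\begin{align}\label{kernel}
H_Aw=0\quad\Longrightarrow\quad\mathcal B(w,R(A))=0.
\end{align}
Fix a connection $\nabla$, and set $\mathcal E_Aw=\big(H_Aw,\nabla\mathcal B(w,R(A))\big)$. This second-order operator has the same kernel as $H_A$.

Let $\mathfrak s_A(\eta)$ be the principal symbol of $H_A$ at a real covector $\eta\ne0$. It is the composition of $L(\eta)$ with an isomorphism, and it is symmetric. Its kernel thus coincides with that of $L^*(\eta)$. By~\eqref{Lstar} and Lemma~\ref{lem_alg}, this kernel contains $\Lambda(A,\eta,Z)$ for every $Z$, and
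\begin{align}\label{symbol}
\mathfrak s_A(\eta)W=0\quad\Longleftrightarrow\quad W=\frac{2\Lambda(A,\eta,W\eta)}{A(\eta,\eta)}.
\end{align}
The principal symbol of $\mathcal B(\cdot,T)$ takes $W$ to $T(W\eta,\cdot)$. Hence $\mathcal E_A$ has injective symbol whenever $R(A)$ is nondegenerate.

\begin{lemma}\label{lem_kernel}
The set $\mathcal N_1$ of metrics $G\in\mathcal N$ such that $\ker H_{A(G)}=\mathbb RA(G)$ is open and dense in $\mathcal N$.
\end{lemma}

\begin{proof}
The dimension of $\ker H_A=\ker\mathcal E_A^*\mathcal E_A$ is finite and upper semicontinuous on $\mathcal N$. (Adjoints refer to fixed $L^2$ products.) Therefore, $\mathcal N_1$ is open, and the dimension is locally constant on an open dense subset of $\mathcal N$. Take $A$ in this subset and $w\in\ker H_A$. We must show that $w\in\mathbb RA$. Denote $T=R(A)$.

Given a symmetric tensor density $a$, let $w_t$ be the orthogonal projection of $w$ onto $\ker H_{A+ta}$. Because the dimension is constant, $w_t$ is smooth in $t$ near 0. Its derivative $\dot w$ at $t=0$ is orthogonal to $\ker H_A$. Differentiating $H_{A+ta}w_t=0$ gives
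\begin{align}\label{var1}
H_A\dot w=-R_A''(a,w).
\end{align}
Pair this with $w$. By symmetry, $\int\langle a,R_A''(w,w)\rangle=0$ for all $a$, so $R_A''(w,w)=0$. The same reasoning applies at $A+ta$ and shows that $R_{A+ta}''(w_t,w_t)=0$. Differentiating this equality and~\eqref{kernel}, we obtain
\begin{align}\label{var2}
2R_A''(w,\dot w)=-R_A'''(a,w,w),\qquad\mathcal B(\dot w,T)=-\mathcal B(w,H_Aa).
\end{align}
The elliptic estimate for $\mathcal E_A$ now implies
\begin{align}\label{var3}
\|\dot w\|_{L^2}\le C\|\mathcal E_A\dot w\|_{H^{-2}}\le C'\|a\|_{H^2}.
\end{align}
Formulas~\eqref{var1}--\eqref{var3} extend to complex $a$ by linearity.

Assume $w$ is not proportional to $A$ at some point. By Lemma~\ref{lem_alg}, there are a ball $D$ around this point and a constant covector $\eta$ such that $w_\eta=A(\eta,\eta)w-w(\eta,\eta)A$ is nondegenerate on $D$. Take $a=\lambda^{-2}e^{i\lambda\eta(z)}a_0$ with $a_0$ supported in $D$. By~\eqref{var3}, the tensors $e^{-i\lambda\eta(z)}\dot w$ converge weakly in $L^2(D)$ to some $W$ along a sequence $\lambda\to\infty$. Multiply~\eqref{var1} and the first equality in~\eqref{var2} by $\lambda^{-2}e^{-i\lambda\eta(z)}$. Multiply the second equality in~\eqref{var2} by $\lambda^{-1}e^{-i\lambda\eta(z)}$. Passing to the limit in the sense of distributions, we find that
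\begin{align}\label{limits}
\mathfrak s_A(\eta)W=0,\qquad\dot{\mathfrak s}(\eta)W=0,\qquad T(W\eta,Z)=\langle\Lambda(w,\eta,Z),\mathfrak s_A(\eta)a_0\rangle
\end{align}
almost everywhere on $D$ for all $Z$. Here, $\dot{\mathfrak s}(\eta)$ is the derivative of $\mathfrak s_{A+tw}(\eta)$ at $t=0$.

At a point where~\eqref{limits} holds, define
\begin{align*}
W_t=\frac{2\Lambda(A+tw,\eta,W\eta)}{(A+tw)(\eta,\eta)}.
\end{align*}
Then $W_0=W$, $W_t\eta=W\eta$, and $\mathfrak s_{A+tw}(\eta)W_t=0$. The derivative $\dot W$ at $t=0$ therefore satisfies $\dot W\eta=0$ and $\mathfrak s_A(\eta)\dot W=-\dot{\mathfrak s}(\eta)W=0$. By~\eqref{symbol}, it vanishes. On the other hand, $\dot W=2\Lambda(w_\eta,\eta,W\eta)/A(\eta,\eta)^2$. Lemma~\ref{lem_alg} yields $W\eta=0$, and so $W=0$. Because $a_0$ is arbitrary and $\mathfrak s_A(\eta)$ is symmetric, the last equality in~\eqref{limits} now implies $L^*(\eta)\Lambda(w,\eta,Z)=0$ for all $Z$. This contradicts Lemma~\ref{lem_alg}.

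Thus, $w=fA$ for a function $f$. By~\eqref{kernel}, we have $0=\mathcal B(fA,T)=T(A\,df,\cdot)$. Hence $f$ is constant.
\end{proof}

The next lemma uses a finite-dimensional reduction as in S.~Smale's version of Sard's theorem~\cite{SS65}.

\begin{lemma}\label{lem_Sard}
Let $T_t$ be a smooth family of nondegenerate tensors on $M$ defined for $t$ near $0\in\mathbb R^m$. Suppose $\Ric(g)=T_0$ and $\int\langle A(g),\partial T_t/\partial t_l\rangle\ne0$ at $t=0$ for some $l$. Then there are neighborhoods $\mathcal U$ of $g$ and $\mathcal V$ of $0$ such that $\{t\in\mathcal V\,|\,T_t\in\Ric(\mathcal U)\}$ has Lebesgue measure zero.
\end{lemma}

\begin{proof}
Consider the smooth map $\mathcal F(A,t)=\big(R(A)-T_t,\nabla\mathcal B(A,T_t)\big)$, where $A$ is of class $H^{n+3}$ and the values are of class $H^{n+1}$. It vanishes whenever $R(A)=T_t$. Its derivative in $A$ at $(A(g),0)$ is $\mathcal E_{A(g)}$, which has closed range and finite-dimensional kernel. Let $\Pi$ be the orthogonal projection onto this range. By the implicit function theorem, the zeros of $\Pi\mathcal F$ near $(A(g),0)$ form a smooth family $(A(t,\zeta),t)$ with $\zeta$ in the kernel. Set
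\begin{align*}
f(t,\zeta)=\mathcal S(A(t,\zeta))-\int\langle A(t,\zeta),T_t\rangle.
\end{align*}
At every point where $R(A(t,\zeta))=T_t$, the definition of $\mathcal S$ and formula~\eqref{gradient} give
\begin{align*}
f=0,\qquad\frac{\partial f}{\partial\zeta}=0,\qquad\frac{\partial f}{\partial t_l}=-\int\Big\langle A(t,\zeta),\frac{\partial T_t}{\partial t_l}\Big\rangle.
\end{align*}
Hence $\{f=0\}$ is a smooth hypersurface near the base point, and all nearby solutions are critical points of its projection $(t,\zeta)\mapsto t$. Sard's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_closed}]
Define $\mathcal C_N(M)$ by means of a fixed background metric. For $G\in\mathcal N_1$, let $\mathcal P_N(G)$ be the set of $g\in\mathcal C_N(M)$ such that $\Ric(g)=\Ric(G)$ and $\|g-cG\|_{C^0}\ge1/N$ for all $c>0$. If $G_j\to G$ in $\mathcal N_1$ and $g_j\in\mathcal P_N(G_j)$, then~\eqref{elliptic} shows that a subsequence of $g_j$ converges smoothly to an element of $\mathcal P_N(G)$. In particular, $\mathcal P_N(G)$ is compact, and the set $\mathcal Z_N=\{G\in\mathcal N_1\,|\,\mathcal P_N(G)\ne\emptyset\}$ is closed in $\mathcal N_1$.

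Take $G\in\mathcal Z_N$. For each $g\in\mathcal P_N(G)$, the density $A(g)$ is not a constant multiple of $A(G)$, so $H_{A(G)}A(g)\ne0$. By compactness and the symmetry of $H_{A(G)}$, there are $a_1,\ldots,a_m$ such that, for each $g\in\mathcal P_N(G)$, one of the integrals $\int\langle A(g),H_{A(G)}a_l\rangle$ is nonzero. Define $G_t$ by $A(G_t)=A(G)+\sum_lt_la_l$. Lemma~\ref{lem_Sard} applies to $T_t=\Ric(G_t)$ and to every $g\in\mathcal P_N(G)$. Finitely many of the resulting neighborhoods $\mathcal U$ cover $\mathcal P_N(G)$. By the previous paragraph, they also cover $\mathcal P_N(G_t)$ for small $t$. Thus, $G_t\notin\mathcal Z_N$ for almost every small $t$, and $\mathcal Z_N$ is nowhere dense.

A generic $G$ satisfies the conclusion of Theorem~\ref{thm_uniq} and lies neither in $\mathcal N\setminus\mathcal N_1$ nor in any $\mathcal Z_N$. Such a $G$ has the required property whether or not $\Ric(G)$ degenerates.
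\end{proof}

\begin{remark}
There is no closed manifold on which the word ``generic'' can be dropped from Theorem~\ref{thm_closed}. Embed $[0,1]\times\mathbb T^{n-1}$ in a ball, and choose a metric equal to $dr\otimes dr+G_0$ on this set, with $G_0$ a flat metric on the torus. Replace $dr\otimes dr$ by $f^2(r)\,dr\otimes dr$, where $f>0$ and $f=1$ near the endpoints. This changes the volume but neither the Ricci tensor nor the metric outside the ball.
\end{remark}

\section{Multiples of a definite tensor}\label{sec_mult}

D.~DeTurck and N.~Koiso proved in~\cite{DDTNK84} that large multiples of a positive-definite tensor on a closed manifold are not Ricci tensors. Lemma~\ref{lem_Sard} gives a complement to their theorem. It covers both signs and all sizes, and it requires no genericity.

\begin{proposition}
Let $T$ be a positive-definite tensor on the closed manifold $M$. The set of $c\in\mathbb R$ such that $cT$ is the Ricci tensor of a Riemannian metric on $M$ has Lebesgue measure zero.
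\end{proposition}

\begin{proof}
Suppose $\Ric(g)=cT$ with $c\ne0$. Since $\int\langle A(g),T\rangle>0$, Lemma~\ref{lem_Sard} applies to the family $T_t=(c+t)T$. The space of all such pairs $(g,c)$ is second countable, so countably many of the resulting neighborhoods cover it.
\end{proof}

\end{document}
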